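\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\Orth}{\mathrm O}
\newcommand{\TO}{\widetilde{\mathrm O}^+}
\newcommand{\latt}[1]{\langle #1\rangle}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}

\title{The moduli space of polarised K3 surfaces of degree 96 and Borcherds products}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the moduli space of polarised K3 surfaces of degree $96$, that is, of genus $49$, has Kodaira dimension one. Its canonical ring is a polynomial ring in two Borcherds products of weight $19$. Thus this $19$-dimensional modular variety is neither uniruled nor of general type: it is swept out by a pencil of varieties of Kodaira dimension zero.
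\end{abstract}

\section{Introduction}

The moduli space $\cF_{2d}$ of complex K3 surfaces with a primitive polarisation of degree $2d$ is a modular variety of dimension $19$. In a number of small degrees it is unirational, by work of Mukai beginning with \cite{Mu}, and Farkas and Verra \cite{FV2} proved this for $d=21$. In large degree its birational type is studied by means of quasi-pullbacks of the Borcherds form $\Phi_{12}$, first used for this purpose by Kond\=o \cite{Ko}. Gritsenko, Hulek and Sankaran \cite{GHS1} showed in this way that $\cF_{2d}$ is of general type for $d>61$ and for $d=46$, $50$, $54$, $57$, $58$, $60$. Peterson and Sankaran added $d=52$ (see \cite{Pe}).

For the eleven values
$$
d=40,\ 42,\ 43,\ 48,\ 49,\ 51,\ 53,\ 55,\ 56,\ 59,\ 61
$$
the method of \cite{GHS1} gives a cusp form of weight exactly $19$, and so it shows only that the Kodaira dimension is non-negative. Computations of Peterson \cite{Pe} indicate that seven of these spaces, including the one with $d=48$, are not of general type. That conclusion is conditional on the effective cone being generated by Noether--Lefschetz divisors, and it does not give the value of the Kodaira dimension.

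In this paper we settle the case $d=48$. We show that the $m$-th plurigenus of $\cF_{96}$ is $m+1$ and we determine the canonical ring: see Theorem~\ref{main}. In particular the Kodaira dimension of a moduli space of polarised K3 surfaces can lie strictly between $0$ and $19$. We do not treat the other ten values.

The lower bound is easy, because $E_8$ contains two inequivalent vectors of square $96$ orthogonal to exactly $14$ roots. They give two canonical forms $F_1$ and $F_2$. For the upper bound we study the four Noether--Lefschetz divisors on which $F_2$ vanishes and $F_1$ does not. We show that the quotient of any $m$-canonical form by $F_1^m$ is constant on one of them (Section~\ref{secU}) and takes the same value on the other three (Section~\ref{secrest}).

The usual way to bound a pluricanonical system is to cover the components of a canonical divisor by curves, as was done for spin curves of genus $8$ in \cite{FV1}. Our curves cover only certain subvarieties of codimension $2$ and $3$. They are pencils of K3 surfaces on a quadric threefold, with reducible base curve (Section~\ref{secpencil}). The resulting inequalities pass to larger subvarieties by repeated quasi-pullback (Section~\ref{secrank3}). The Heegner divisors that are left over have small degree. We deal with them using Eisenstein series, by a version for several divisors of the extremality criterion of Barros, Flapan and Zuffetti \cite{BFZ}. All the calculations can be checked by hand.

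\section{Lattice polarised K3 surfaces and modular forms}

Let $\Lambda$ be an even lattice of signature $(1,\rho-1)$ with $\rho\le5$. We write $D(\Lambda)=\Lambda^\vee/\Lambda$, and we take determinants in absolute value. A \emph{root} is a vector of square $-2$, except in the positive definite lattice $E_8$. The \emph{divisor} of $x\in\Lambda$ is the positive generator of $x\cdot\Lambda$.

By \cite{Nik} there is a primitive embedding of $\Lambda$ in $3U\oplus2E_8(-1)$, unique up to isometry. Its orthogonal complement $L_\Lambda$ contains $2U$, and $\Orth^+(L_\Lambda)$ maps onto $\Orth(D(L_\Lambda))\cong\Orth(D(\Lambda))$. The kernel is the stable orthogonal group $\TO(L_\Lambda)$. It acts on the period domain $\cD(L_\Lambda)$ of $\Lambda$-polarised K3 surfaces. For $v\in L_\Lambda^\vee$ with $v^2<0$ we denote by $\cD_v$ the hyperplane $(v,Z)=0$, and we call $-v^2$ the \emph{norm} of $v$.

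\begin{definition}
A \emph{form of type $(k,m)$ on $\Lambda$} is a non-zero holomorphic modular form of weight $k$ for $\TO(L_\Lambda)$, with a character of finite order, which vanishes to order at least $m\ge0$ on $\cD_\alpha$ for every root $\alpha\in L_\Lambda$.
\end{definition}

An \emph{extension} of $\Lambda$ is an even lattice $\Lambda'=\Lambda+\ZZ x$ of signature $(1,\rho)$. Write $x=u+v$ with $u\in\Lambda^\vee$ and $v\perp\Lambda$. The extension is determined by its \emph{class} $\pm u\in D(\Lambda)$ and its \emph{norm}
$$
\nu=-v^2=\det\Lambda'/\det\Lambda .
$$
If $2\nu\notin\ZZ$ then the class has order greater than $2$. The primitive vectors of $L_\Lambda^\vee$ with given class and norm form one orbit of $\TO(L_\Lambda)$, by the Eichler criterion \cite[Proposition 3.3]{GHS2}. So a form $G$ on $\Lambda$ has a well-defined order $j=\ord_{\Lambda'}G$ along the corresponding hyperplanes. Its \emph{quasi-pullback} is
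$$
G|_{\Lambda'}=\left.\frac{G(Z)}{(v,Z)^j}\right|_{\cD_v}.
$$
If $G$ has type $(k,m)$ then $G|_{\Lambda'}$ has type $(k+j,m)$. It also inherits the zeros of $G$ along the other hyperplanes: if $\Lambda'+\ZZ y$ is an extension of $\Lambda'$, then
\begin{equation}\label{inherit}
\ord_{\Lambda'+\ZZ y}(G|_{\Lambda'})\ge\ord_{\Lambda+\ZZ y}G .
\end{equation}

The \emph{symmetrisation} of $G$ is the product of its translates under $\Orth^+(L_\Lambda)/\TO(L_\Lambda)$. It has type $(nk,nm)$ for some $n\geq1$. It has equal orders along any two extensions of the same norm whose classes are equivalent under $\Orth(D(\Lambda))$.

\section{Cusp forms of canonical weight and the root system $E_8$}

Let $h^2=96$ and
$$
L=L_{\latt h}=2U\oplus2E_8(-1)\oplus\latt{-96}.
$$
Then $\cF_{96}$ is birational to $\TO(L)\backslash\cD(L)$. Let $R_m$ be the space of modular forms of weight $19m$ and character $\det^m$ that vanish to order at least $m$ on the root hyperplanes. The reflections in roots belong to $\TO(L)$, so every $m$-canonical form on a smooth projective model $X$ of $\cF_{96}$ gives an element of $R_m$.

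We number the fundamental weights $\omega_i$ of $E_8$ as in \cite{Bou} and put
$$
\lambda_1=\omega_2+\omega_3+\omega_6,\qquad
\lambda_2=\omega_1+\omega_5+\omega_7+\omega_8 .
$$
Their scalar products with $\omega_1,\dots,\omega_8$ are
$$
(18,27,36,53,43,33,22,11)\quad\text{and}\quad(18,26,35,52,43,33,23,12).
$$
Both have square $96$. The roots orthogonal to them form the systems $2A_2+A_1$ and $A_3+A_1$, each with $14$ roots. The vector $\lambda_i$ defines an embedding of $L$ in $II_{2,26}=2U\oplus3E_8(-1)$.

The Borcherds form $\Phi_{12}$ for $II_{2,26}$ has weight $12$, and its divisor is the sum of the root hyperplanes \cite{Bo}. We divide it by the seven linear forms given by the positive roots orthogonal to $L$, and restrict it to $\cD(L)$, as in \cite{BKPS}. The result is a cusp form $F_i$ of weight $19$ and character $\det$ \cite[Theorems 6.2 and 4.2]{GHS1}. By Freitag's criterion \cite[Kap.~III, Hilfssatz 2.1]{Fr} such a cusp form is a canonical form on $X$.

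Our main result is the following.

\begin{theorem}\label{main}
The canonical ring of $\cF_{96}$ is the polynomial ring
$$
\bigoplus_{m\ge0}H^0(X,mK_X)=\bigoplus_{m\ge0}R_m=\CC[F_1,F_2].
$$
Hence $\cF_{96}$ has Kodaira dimension $1$, and its Iitaka fibration is given by $F_2/F_1$.
\end{theorem}

We first find the divisors of the two forms. For $1\le r\le47$, $r\ne24$, write
$$
r^2=192n+\Delta(r),\qquad 0<\Delta(r)<192 .
$$
Let $\Lambda_r=\latt{h,x}$ be the extension with $h\cdot x=r$ and $x^2=2n$. It has determinant $\Delta(r)$ and class $\pm r\in\ZZ/96\ZZ$. Let $Z_r$ be the union of its hyperplanes. We put
$$
\mu_i(r)=\#\{x\in E_8\mid x^2=2n+2,\ (x,\lambda_i)=r\},\qquad \mu_i(24)=\mu_i(48)=0 .
$$
Projecting the roots of $II_{2,26}$ to $L^\vee$, we see that the divisor of $F_i$ consists of the root hyperplanes, each taken once, together with $\mu_i(r)\cD_v$ for every $v\in L^\vee$ of class $r$ and norm $\Delta(r)/96$.

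\begin{lemma}\label{mu}
Apart from $r=24$ and $48$, we have $\mu_1(r)=0$ exactly for $r=12$, $13$, $19$, $23$, $30$, $39$, $41$, and $\mu_2(r)=0$ exactly for $r=13$, $19$, $27$, $36$, $39$. Moreover
\begin{gather*}
\mu_2(12)=\mu_2(23)=\mu_2(30)=\mu_2(41)=1,\\
\mu_1(27)=\mu_1(33)=\mu_1(36)=1,\qquad \mu_1(18)=2,\\
\mu_1(r)=3\quad\text{for } r=10,\ 11,\ 17,\ 22,\ 26,\ 38,\ 43,\ 47.
\end{gather*}
\end{lemma}

\begin{proof}
The table lists the dominant vectors of square $2n+2$ and the maximum $m_i$ of their products with $\lambda_i$.
$$
\begin{array}{c|c|l|c|c}
n&r&\text{dominant vectors}&m_1&m_2\\ \hline
0&1\text{--}13&\omega_8&11&12\\
1&14\text{--}19&\omega_1&18&18\\
2&20\text{--}23&\omega_7&22&23\\
3&25\text{--}27&\omega_2,\ 2\omega_8&27&26\\
4&28\text{--}30&\omega_1+\omega_8&29&30\\
5&31\text{--}33&\omega_6&33&33\\
6&34\text{--}36&\omega_3,\ \omega_7+\omega_8&36&35\\
7&37\text{--}39&2\omega_1,\ \omega_2+\omega_8&38&38\\
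8&40,\ 41&\omega_1+\omega_7,\ 3\omega_8&40&41\\
9&42,\ 43&\omega_5,\ \omega_1+2\omega_8&43&43\\
10&44,\ 45&\omega_1+\omega_2,\ \omega_6+\omega_8&45&45\\
11&46,\ 47&\omega_3+\omega_8,\ 2\omega_7&47&47
\end{array}
$$
Clearly $\mu_i(r)=0$ if $r>m_i$. One can pass from a dominant vector $\omega$ to $-\omega$ by subtracting simple roots, staying among the weights of the representation of highest weight $\omega$. Each step lowers the product with $\lambda_i$ by $0$ or $1$. So if $r\le m_i$ there is an $x$ with $(x,\lambda_i)=r$ and $x^2\le2n+2$. Since $x^2\ge r^2/96>2n$, we get $\mu_i(r)>0$.

For $r=m_i$ the vectors to be counted form the orbits of the maximising dominant vectors under the stabiliser $W_i$ of $\lambda_i$ in the Weyl group. This gives all the stated values except those for $r=10$, $17$, $26$. In these cases $r=m_1-1$, and no dominant vector has product $r$ with $\lambda_1$. A $W_1$-dominant solution is therefore obtained from a maximising vector by one simple reflection. The solutions so obtained are $\omega_5-\omega_6$, $\omega_4-\omega_3$ and $\omega_4-\omega_2$ respectively. Each has a $W_1$-orbit of length $3$.
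\end{proof}

An imprimitive vector of norm less than $2$ is a multiple of one with $\Delta<48$, for which $\mu_1>0$. So the hyperplanes on which $F_2$ vanishes and $F_1$ does not are exactly those of $Z_{12}$, $Z_{23}$, $Z_{30}$ and $Z_{41}$, and these zeros are simple. The rest of the paper is devoted to the next theorem.

\begin{theorem}\label{fibre}
Let $G\in R_m$.
\begin{itemize}
\item[\rm(i)] There is a constant $c$ such that $G-cF_1^m$ vanishes on $Z_{12}$.
\item[\rm(ii)] If $G$ vanishes on $Z_{12}$ then it vanishes on $Z_{23}$, $Z_{30}$ and $Z_{41}$.
\end{itemize}
\end{theorem}

\begin{proof}[Deduction of Theorem~\ref{main}]
Put $\psi=F_2/F_1$ and $A=\bigcup_mR_m/F_1^m$. By Theorem~\ref{fibre} we have $A=\CC+\psi A$. So an element of $A$ of order $j$ along $Z_{12}$ equals $c\psi^j$ up to terms of higher order. For $0\neq G\in R_m$ this order is $O(m)$, since the divisor of $G$ has degree proportional to $m$ on the Baily--Borel compactification. Hence $\dim R_m=O(m)$, and every element of $A$ is algebraic over $\CC(\psi)$.

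Consider the lattice $\latt{h,e,x}$ with $\latt{h,e}=\Lambda_{12}$, $\latt{h,x}=\Lambda_{27}$ and $e\cdot x=3$. Its projection to $h^\perp$ has Gram matrix $-\frac1{96}\left(\begin{smallmatrix}144&36\\36&153\end{smallmatrix}\right)$. Up to sign, the two basis vectors are its only non-zero vectors of norm at most $2$. By Lemma~\ref{mu}, near a general point of the intersection of their hyperplanes, $F_1$ and $F_2$ are part of a system of local coordinates.

Blow up this intersection. The function $G/F_1^m$ is meromorphic near the exceptional divisor and is algebraically dependent on $\psi$, so it is a rational function of $\psi$. Since $G$ is holomorphic, it is a polynomial of degree at most $m$. Thus $\bigoplus R_m=\CC[F_1,F_2]$. The canonical ring is a subring containing $F_1$ and $F_2$.
\end{proof}

\section{Pencils of K3 surfaces on the quadric threefold}\label{secpencil}

We use seven lattices $\Lambda$ of rank $\rho=3$ or $4$. Each has a basis $H,C_1,\dots,C_{\rho-1}$ with $H^2=6$, and we define $C_\rho$ by
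$$
C_1+\dots+C_\rho=3H .
$$
The \emph{degree} of a vector is its product with $H$. The table gives the degrees $d_i$ of the $C_i$, and the products $p_{ij}=C_i\cdot C_j$ for $i<j$ in lexicographic order. An asterisk means $C_i^2=0$, and otherwise $C_i^2=-2$. We denote the number of asterisks by $g$.
$$
\begin{array}{c|l|l|c|c}
&d_i&p_{ij}&\det\Lambda&22-\rho+g\\ \hline
\mathrm{I}&6,\,6^*,6^*&10,10,8&192&21\\
\mathrm{II}&7^*,6^*,5^*&12,9,6&144&22\\
\mathrm{III}&2,\,4,\,6^*,6^*&2,2,4,7,5,9&288&20\\
\mathrm{IV}&2,\,5,\,5,\,6^*&2,4,2,6,9,7&332&19\\
\mathrm{V}&2,\,4,\,5,\,7^*&2,3,3,4,8,10&380&19\\
\mathrm{VI}&2,\,4,\,5,\,7^*&2,2,4,5,7,10&392&19\\
\mathrm{VII}&2,\,4,\,6,\,6^*&2,3,3,7,5,10&380&19
\end{array}
$$

\begin{definition}
An even hyperbolic lattice containing $\Lambda$ is \emph{good} if it has no isotropic vector of degree $1$, $2$ or $3$, no root of degree $0$, and no root $\delta$ with $0<\deg\delta\le\min(3,d_i-1)$ and $\delta\cdot C_i<0$ for some $i$.
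\end{definition}

We describe an extension $\Lambda+\ZZ\delta$ by a root by giving the numbers $(\deg\delta;\,\delta\cdot C_1,\dots,\delta\cdot C_\rho)$. In case IV we call $(0;-1,0,0,1)$ the \emph{nodal extension} $\Lambda_{\rm nod}$. It has determinant $456$.

\begin{theorem}\label{pencil}
Let $G$ be a form of type $(k,m)$ on one of the lattices in the table. Then
$$
k\ge(22-\rho+g)m+\sum_{\Lambda'}\ord_{\Lambda'}G ,
$$
where $\Lambda'$ runs through any finite set of distinct good extensions whose classes have order greater than $2$. In case {\rm IV} one may add $2\ord_{\Lambda_{\rm nod}}G$ to the right-hand side.
\end{theorem}

For the proof we need two lemmas. The form $N(x)=(\deg x)^2/6-x^2$ is positive definite modulo $H$. All the vectors excluded by the definition of a good lattice have $N\le7/2$. We have
$$
N\Bigl(\sum x_iC_i\Bigr)=\sum_{i<j}s_{ij}(x_i-x_j)^2,\qquad s_{ij}=p_{ij}-d_id_j/6,
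$$
and $s_{ij}\ge0$ throughout the table. Put $C_J=\sum_{i\in J}C_i$ for non-empty proper subsets $J$. Modulo $H$, each element of $\Lambda$ is a sum $\sum_lC_{J_l}$ over a chain $J_1\subseteq J_2\subseteq\cdots$. The summands have non-negative products with respect to $N$. So for $\delta$ in any hyperbolic lattice containing $\Lambda$,
\begin{equation}\label{chain}
N\Bigl(\delta+\sum_lC_{J_l}\Bigr)-N(\delta)\ge\sum_l\bigl(N(\delta+C_{J_l})-N(\delta)\bigr).
\end{equation}
One has $N(C_J)>7/2$ unless $d_1=2$ and $C_J\equiv\pm C_1$ modulo $H$, in which case $N(C_J)=8/3$. Taking $\delta=0$ in \eqref{chain}, we see that the seven lattices are themselves good.

\begin{lemma}\label{model}
Let $S$ be a K3 surface whose Picard lattice contains $\Lambda$ primitively and is good, marked so that $H$ is ample. Then $H$ embeds $S$ as an anticanonical divisor in a smooth quadric $Q\subset\PP^4$. Each $C_i$ is the class of a smooth rational curve or of an elliptic pencil.
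\end{lemma}

\begin{proof}
There is no isotropic class of degree $1$ or $2$, so by \cite{SD} $H$ embeds $S$ as a complete intersection of a quadric and a cubic. The quadric has rank at least $4$ because $S$ is smooth. If it had rank $4$, its planes would cut out an elliptic pencil of degree $3$.

Suppose that $\delta\ne C_i$ is an irreducible curve with $\delta\cdot C_i<0$. Then $\delta$ is a root and $\deg\delta<d_i\le7$, so $\deg\delta\ge4$. If $C_i^2=0$, the reflection of $C_i$ in $\delta$ is isotropic of degree between $1$ and $3$, which is excluded. If $C_i^2=-2$, then $C_i-\delta$ has degree between $1$ and $3$ and square at least $-2$. Its square is not positive, by the Hodge index theorem, and it is not isotropic. So it is a root, and its product with $C_i$ is $-1$. This is excluded too. Thus $C_i$ is irreducible if it is a root, and is nef and primitive if it is isotropic.
\end{proof}

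Choose smooth curves $C_i$ in these classes. The data $(S,C_1,\dots,C_\rho)$ form an irreducible family $\cP$, since the periods with good Picard lattice are the complement of finitely many Heegner divisors. The curve $\sum C_i$ is the base locus of a pencil of anticanonical divisors of $Q$.

Blow up $C_1,\dots,C_\rho$ one after another, as in the construction of building blocks in \cite{CHNP}. We get a smooth threefold $V$. The strict transform of $S$ is isomorphic to $S$, is anticanonical and has trivial normal bundle. It is therefore a fibre of a morphism
$$
\pi\colon V\to\PP^1,\qquad \omega_{V/\PP^1}=\pi^*\mathcal O(1).
$$
The image of $H^2(V,\ZZ)$ in $H^2(S,\ZZ)$ is $\Lambda$, so this is a family of $\Lambda$-polarised K3 surfaces. Its period map does not depend on the order of the blow-ups.

\begin{lemma}\label{rdp}
For a general element of $\cP$ all fibres of $\pi$ have at most rational double points.
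\end{lemma}

\begin{proof}
An integral Gorenstein surface with trivial dualising sheaf has at most rational double points if and only if its resolution has $p_g>0$. No exceptional divisor of $V\to Q$ lies in a fibre, since each meets $S$. So the assertion is equivalent to the same assertion for the pencil on $Q$, and that is an open condition. The pencils of case VII are limits of those of case I, in which one elliptic curve becomes $C_1+C_2$. We may therefore assume that we are in one of the cases II--VII. Then $C_\rho$ is isotropic with divisor $1$.

Take $\Pic S=\Lambda$ and let $Y$ be the blow-up of $C_1,\dots,C_{\rho-1}$. As $-K_Y|_S=C_\rho$, the system $|-K_Y|$ defines a genus one fibration $\phi\colon Y\to\PP^2$. The restriction $\Pic Y\to\Lambda$ is an isomorphism, so no surface is contracted to a point. It is enough to prove the assertion for the preimages of the lines through a general point of $\PP^2$.

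The preimage of a very general line has Picard rank $\rho\le4$. So, outside a finite set $\Sigma\subset\PP^2$, the singular fibres of $\phi$ are Kodaira fibres with at most three components, and they are equisingular along the discriminant curve. A line through a general point has smooth preimage unless it is a general tangent to that curve or a general line through some $q\in\Sigma$.

In the first case $\phi$ has the local form $(x,y,z)\mapsto(b(x,y),z)$, where $b$ has a simple singularity. The preimage of a simple tangent is then isomorphic to $b(x,y)=z^2$, which is a rational double point.

In the second case we resolve the pencil of lines through $q$ by a smooth modification of $Y$ over the curve $\phi^{-1}(q)$. Let $D_i$ be the exceptional divisors, $a_i>0$ their discrepancies, and $c_i$ their multiplicities in the fixed part of the pencil. A general member $S'$ is a smooth elliptic surface. Its fibre over $q$ is $\sum c_iD_i|_{S'}$, and $K_{S'}=\sum(a_i-c_i)D_i|_{S'}$.

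By Zariski's lemma the canonical divisor of the relatively minimal model is $(a-1)E$, where $E$ is the fibre over $q$ and $a=a_i/c_i>0$ for some $i$. There is a line bundle of degree $1$ on the fibres, so $E$ is not a multiple fibre and $a$ is an integer. Hence $p_g(S')>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{pencil}]
After replacing $G$ by a power we may assume that its character is trivial. For a general element of $\cP$, Lemma~\ref{rdp} shows that $G$ pulls back to a non-zero section of $\pi_*\omega_{V/\PP^1}=\mathcal O(1)$ raised to the power $k$. We count its $k$ zeros. Locally $G$ is divisible by the product of the appropriate powers of the equations of the hyperplanes, so the following contributions may be added.

\smallskip
1) Consider a rational double point on the fibre $t=0$, with Milnor number $\mu$ and Coxeter number $c$. Its roots lie in $L_\Lambda$, and the monodromy acts on them by a Coxeter element. By simultaneous resolution each of the $\mu c/2$ functions $(\alpha,Z(t))$, for $\alpha$ a positive root, is holomorphic in $t^{1/c}$ and vanishes at $0$. So the point contributes at least $m\mu/2$. Comparing Euler numbers gives
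$$
\sum\mu=48-e(V)=48-(4+2\rho-2g).
$$
The total contribution is at least $(22-\rho+g)m$.

\smallskip
2) Let $\Lambda'$ be one of the given extensions. Take an element of $\cP$ with $\Pic S=\Lambda'$. Suppose that the period curve of $\pi$ stays in the corresponding hyperplane $\cD_v$. Then the very general fibre has Picard lattice $\Lambda'$. The monodromy acts on $\Lambda'$ and fixes $\Lambda$. It cannot send $v$ to $-v$, because the class has order greater than $2$. So it fixes $\Lambda'$, contrary to the global invariant cycle theorem.

Thus $S$ is an isolated intersection of the period curve with $\cD_v$. This intersection persists for all nearby elements of $\cP$, and hence for the general one. It contributes at least $\ord_{\Lambda'}G$.

\smallskip
3) In case IV construct $Y$ by blowing up $C_1$ last. A fibre $\delta$ of the last exceptional divisor has intersection numbers $(0;-1,0,0,1)$, and $\phi$ maps it isomorphically to a line. Since $C_1\cdot C_4=2$, two such curves $\delta_1$, $\delta_2$ meet a general fibre of $\phi$. Each lies in a fibre of $\pi$ and gives a root on its minimal resolution.

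The lattice $\Lambda+\ZZ\delta_i$ is primitive in the K3 lattice. Indeed, its determinant is $456$, so the only possible index is $2$, and this is excluded because $C_1$ has divisor $2$ in $\Lambda$ while $\delta_i\cdot C_1$ is odd. So the period of that fibre lies on a hyperplane of $\Lambda_{\rm nod}$.

The local monodromy orbit of $\delta_i$ gives distinct hyperplanes, since the class has order greater than $2$. The product of their equations is single-valued, and so it vanishes to order at least $1$. If $\delta_1$ and $\delta_2$ lie in the same fibre, their orbits are different: together with the exceptional curves they are distinct irreducible curves of degree $0$, and are therefore linearly independent. The contribution is at least $2\ord_{\Lambda_{\rm nod}}G$.
\end{proof}

\section{Lattices of rank $3$ and lower bounds for the weight}\label{secrank3}

To apply Theorem~\ref{pencil} we need a supply of good extensions.

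\begin{lemma}\label{good}
Every extension with norm $\nu>19/10$ and non-zero class is good. So are the following extensions by a root $\delta$.
$$
\begin{array}{c|c|c|c|l}
\Lambda&\delta&\det&J&\text{other roots of degree }0,\dots,3\text{ outside }\Lambda\\ \hline
\mathrm{III}&(2;2,0,4,0)&384&\{1\}&(2;2,2,0,2)\\
\mathrm{IV}&(1;0,0,0,3)&464&-&\text{none}\\
\mathrm{IV}&(1;0,0,3,0)&422&\{1,3\}&(2;0,3,0,3)\\
\mathrm{V}&(2;1,0,4,1)&510&\{1,3\}&(3;0,2,0,7),\ (3;2,2,5,0)\\
\mathrm{VI}&(2;1,0,0,5)&572&-&\text{none}
\end{array}
$$
\end{lemma}

\begin{proof}
Suppose $\nu>19/10$. Vectors outside $\Lambda$ have $N\ge\nu$, so none of them is isotropic of degree $1$, $2$ or $3$. Let $\delta\notin\Lambda$ be a root of degree $a$ with $0\le a\le d_i$ and $\delta\cdot C_i<0$. The Cauchy--Schwarz inequality for $N$, applied to $C_i$ and the projection of $\delta$ to $\Lambda^\vee$, gives
$$
(1+ad_i/6)^2<(1/10+a^2/6)\,N(C_i).
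$$
This is impossible, because $N(C_i)<10$ and $N(C_i)\le2+d_i^2/6$. In particular a root of degree $0$ would be orthogonal to $\Lambda$, and then the class would be zero.

In the five listed cases $\nu>1$, so a vector outside $\Lambda$ with $N\le7/2$ lies in $\pm\delta+\Lambda$. We evaluate
$$
N(\delta+C_J)=N(\delta)+N(C_J)+2\sum_{i\in J}\bigl(d_i\deg\delta/6-\delta\cdot C_i\bigr)
$$
for the $14$ subsets $J$. It exceeds $7/2$ except for the subset in the table. For that subset it equals $8/3$, $8/3$ and $7/2$ respectively, so it is at least $N(\delta)$, and $N(\delta+2C_J)>7/2$. By \eqref{chain} the only vectors to be considered are $\pm\delta$ and $\pm(\delta+C_J)$ modulo $H$. They have $N>2$, and they give $\delta$ and the roots in the last column. All of these have non-negative products with the $C_i$.
\end{proof}

We put $M_c=U\oplus\ZZ w$ with $w^2=-2c$, and $N_c=M_c\oplus\ZZ\alpha$ with $\alpha^2=-2$. Any extension of one of these is generated by a vector $y\perp U$. If $y^2=-2n$, $y\cdot w=t$ and $y\cdot\alpha=j$, its determinant is
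$$
\Delta=4cn-t^2\quad\text{for }M_c,\qquad \Delta=8cn-2t^2-2cj^2\quad\text{for }N_c .
$$
We denote the extension by $[t;\Delta]$ or $[t,j;\Delta]$. Here $t$ matters only up to sign and modulo $2c$, and $j$ only modulo $2$.

In cases IV, V and VI the vector $C_1+C_2$ is isotropic, has divisor $1$ and is orthogonal to the root $C_1$. So these lattices are $N_{83}$, $N_{95}$ and $N_{98}$. In case IV we may take $\alpha=C_1$ and $C_1+C_2\in U$. The extensions found above are then
\begin{equation}\label{list}
\begin{array}{ll}
N_{83}:&[10,0;464],\quad[11,0;422],\quad\Lambda_{\rm nod}=[41,1;456];\\
N_{95}:&[45,0;510];\\
N_{98}:&[20,1;572].
\end{array}
\end{equation}
For $N_{83}$ the class is determined by $\Delta$ and $j\equiv\delta\cdot C_1$. In the other two cases it is determined by $\Delta$ alone. For all the extensions in the table of Lemma~\ref{good} we have $2\nu\notin\ZZ$, so Theorem~\ref{pencil} applies to them.

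The next construction allows us to descend from rank $4$ to rank $3$. Let $\Lambda=\Lambda_0+\ZZ x$ be an extension of norm $\nu>1$, and let $v$ be the component of $x$ orthogonal to $\Lambda_0$. Its \emph{double} is the extension $\Lambda+\ZZ x'$ of $\Lambda$ defined by
$$
x'-x\perp\Lambda_0,\qquad x'^2=x^2,\qquad x\cdot x'=x^2+2 .
$$
It has norm $4-4/\nu$ and class $\pm2v/\nu$.

\begin{lemma}\label{descent}
Suppose that $\Lambda$ is one of the lattices {\rm IV, V, VI}, and that the double of $\Lambda\supset\Lambda_0$ is good, with class of order greater than $2$. Let $\Lambda+\ZZ y_i$ be distinct extensions from the list \eqref{list}, different from the double. Put $n_i=2$ for the nodal extension and $n_i=1$ otherwise. Then every form $G$ of type $(k,m)$ on $\Lambda_0$ satisfies
$$
k\ge19m+\sum n_i\ord_{\Lambda_0+\ZZ y_i}G .
$$
\end{lemma}

\begin{proof}
Put $j=\ord_\Lambda G$. By \eqref{inherit} the form $G|_\Lambda$ has order at least $j$ along the double. It has weight $k+j$, so $j$ cancels from the inequality of Theorem~\ref{pencil}.
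\end{proof}

\begin{proposition}\label{rank3}
A form $G$ of type $(k,m)$ on the lattice in the first column satisfies the inequality in the second.
$$
\begin{array}{lll}
\rm(a)&\latt2\oplus\latt{-2}\oplus\latt{-48}\quad&k\ge21m\\
\rm(b)&M_{72}&k\ge22m\\
\rm(c)&U(3)\oplus\latt{-24}&k\ge20m\\
\rm(d)&M_{96}&k\ge19m+\ord_{[45;279]}G\\
\rm(e)&M_{84}&k\ge19m+2\ord_{[42;252]}G+\ord_{[11;215]}G\\
\rm(f)&M_{108}&k\ge19m+2\ord_{[56;320]}G
\end{array}
$$
\end{proposition}

\begin{proof}
(a), (b). If we divide the form of lattice I by $2$ we get an odd lattice of determinant $24$ with an isotropic vector of divisor $1$. Such a lattice is $\latt1\oplus\latt{-1}\oplus\latt{-24}$. Lattice II has an isotropic vector of divisor $1$, so it is $M_{72}$. Now apply Theorem~\ref{pencil}.

(c). In lattice III the vectors
$$
f=C_1+C_2,\qquad e=f+C_3-H,\qquad w=H-C_1-2e-2f
$$
span $P=U(3)\oplus\latt{-24}$, with $e\cdot f=3$ and $w^2=-24$, and lattice III is $P+\ZZ C_1$. The products of $C_1$ with $e,f,w$ are $(0,0,4)$. Those of the root $\delta$ of Lemma~\ref{good} are $(4,2,-12)$. So both $P+\ZZ C_1$ and $P+\ZZ\delta$ have norm $4/3$. Their classes in $D(P)\cong(\ZZ/3\ZZ)^3\times\ZZ/8\ZZ$ have the same $2$-part, and their $3$-parts are equivalent by Witt's theorem. After symmetrisation $G$ has the same order $j$ along both. Theorem~\ref{pencil} and \eqref{inherit} give $k+j\ge20m+j$.

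(d), (e). The vector $w+\alpha$ defines embeddings $M_{96}\subset N_{95}$ and $M_{84}\subset N_{83}$. The doubles have norms $188/95$ and $164/83$, so they are good by Lemma~\ref{good}, and Lemma~\ref{descent} applies. The generators $y$ of $[45,0;510]$, $[41,1;456]$ and $[11,0;422]$ have $n=6$, $6$ and $1$. They give the extensions $[45;279]$, $[42;252]$ and $[11;215]$.

(f). The vector $w+5\alpha$ defines an embedding $M_{108}\subset N_{83}$, whose double is $[10,0;464]$. If $y$ is the generator of $[41,1;456]$, then $y-\alpha$ has square $-16$ and product $56$ with $w+5\alpha$. So it gives $[56;320]$, and we apply Lemma~\ref{descent} again.
\end{proof}

\section{The lattice $U(12)$ and Eisenstein series}\label{secU}

In this section we prove Theorem~\ref{fibre}(i). We have $\Lambda_{12}=\latt{e,f}\cong U(12)$, where $e^2=f^2=0$, $e\cdot f=12$ and $h=f+4e$. The form $F=F_1|_{\Lambda_{12}}$ has weight $19$. It is enough to prove the following.

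\begin{proposition}\label{unique}
Every form $G$ of type $(19m,m)$ on $U(12)$ is a constant multiple of $F^m$.
\end{proposition}

The class of an extension by $x$ is $\pm(a,b)\in(\ZZ/12\ZZ)^2$, where $a=x\cdot e$ and $b=x\cdot f$. Its norm is $\ell/6$, where $\ell\equiv ab\bmod12$, and its determinant is $24\ell$. For $\ell<12$ we denote the extension by its class.

The projection of $x$ to $h^\perp$ has class $r$ and norm $\Delta/96$, where
$$
r=b+4a,\qquad \Delta=16\ell+(b-4a)^2 .
$$
For $\ell\ge4$ we find the order of $F$ by adding up $\mu_1(r)$ over the representatives $x$ modulo $h$ with $\Delta\le192$, reducing $\pm r$ modulo $96$ and putting $\mu_1(0)=1$. If $r\ne0$ and $\mu_1(r)>0$ then $\Delta\le153$. It follows that for $\ell\ge10$ the only zeros of $F$ are simple zeros on the root hyperplanes. For $\ell=7$, $8$, $9$, and for the classes of order $12$ with $\ell=6$, Lemma~\ref{mu} gives the following table.
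$$
\begin{array}{c|l|c}
\ell&\text{classes, followed by the values of }r&\ord F\\ \hline
9&(3,3)\ 27&1\\
9&(1,9)\ 13;\ \ (3,7)\ 19;\ \ (9,1)\ 23;\ \ (5,9)\ 41&0\\
8&(1,8)\ 0,12;\ \ (8,1)\ 27,39;\ \ (4,5)\ 33;\ \ (5,4)\ 36,48&1\\
8&(2,10)\ 18&2\\
8&(2,4)\ 12,24;\ \ (4,2)\ 30&0\\
8&(4,8)\ 24,36&1\\
7&(1,7)\ 11;\ \ (7,1)\ 43&3\\
6&(1,6)\ 10;\ \ (5,6)\ 38;\ \ (6,1)\ 47;\ \ (6,5)\ 41,43&3\\
6&(2,3)\ 11,23;\ \ (2,9)\ 17;\ \ (3,2)\ 26;\ \ (3,10)\ 22&3
\end{array}
$$

\begin{lemma}\label{poles}
The function $G/F^m$ has poles at most along $(4,8)$, $(3,6)$, $(6,3)$ and the extensions with $\ell\le5$.
\end{lemma}

\begin{proof}
We apply Proposition~\ref{rank3} to the quasi-pullbacks $G|_{\Lambda'}$, which have weight $19m+\ord_{\Lambda'}G$.

The extension $(3,3)$ is generated by an isotropic $x$. The basis $e$, $x$, $f-e-4x$ shows that it is $U(3)\oplus\latt{-24}$. So $\ord_{(3,3)}G\ge m$ by (c). The extension $(2,10)$ has $x^2=2$, and it is the lattice of (a), by the characterisation used in the proof of (a). So $\ord_{(2,10)}G\ge2m$.

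Working modulo $3$ and modulo $4$ separately, one sees that every class of order $12$ is equivalent to $(1,\ell)$ under $\Orth(D(U(12)))$. Since we may replace $G$ by a translate, it is enough to treat these classes. They have $x^2=0$. The extension is $M_{12\ell}$, with $U=\latt{e,x}$ and $w=f-\ell e-12x$. For $\ell=6$ we get $\ord G\ge3m$ from (b).

An isotropic vector $y$ whose products with $e,f,x$ are $(a,b,s)$ generates the extension of $M_{12\ell}$ with $n=as$ and $t=b-\ell a-12s$. For $\ell=8$ the triple $(3,3,2)$ gives $[45;279]$. So (d) and \eqref{inherit} imply
$$
\ord_{(1,8)}G\ge\ord_{(3,3)}G\ge m .
$$
For $\ell=7$ the triples $(3,3,2)$ and $(1,8,1)$ give $[42;252]$ and $[11;215]$. So (e) implies
$$
\ord_{(1,7)}G\ge2\ord_{(3,3)}G+\ord_{(1,8)}G\ge3m .
$$
Comparison with the table proves the lemma.
\end{proof}

To remove the remaining poles we use the degrees of Heegner divisors. Let $K$ be an even lattice of signature $(2,17)$. We normalise the degree of invariant divisors on $\cD(K)$, taken with respect to the Hodge bundle, so that the divisor of a meromorphic modular form of weight $k$ has degree $k$. The degrees of the Heegner divisors are, up to sign, the coefficients of an Eisenstein series of weight $19/2$: see \cite{Ku}, \cite[Proposition 4.8]{BK1} and \cite{BK2}. Explicitly, the sum of the $\cD_v$ over all $v\in\gamma+K$ of norm $2n$ has degree
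$$
\frac{(2\pi)^{19/2}}{\Gamma(19/2)}\cdot\frac{n^{17/2}}{\sqrt{\det K}}\cdot\mathfrak S,
$$
where
$$
\mathfrak S=\sum_{c\ge1}c^{-19}\sum_{a\in(\ZZ/c\ZZ)^*}\ \sum_{x\in K/cK}
e^{2\pi i a((x+\gamma)^2/2+n)/c}.
$$
If $D(K)$ has at most three generators, then $K$ has an even unimodular summand of rank at least $16$ at every prime. The inner Gauss sum then has absolute value at most $c^{11}$, so $\mathfrak S\le\zeta(7)/\zeta(8)<1.005$. We also have $(2\pi)^{19/2}/\Gamma(19/2)<320.8$.

\begin{proof}[Proof of Proposition~\ref{unique}]
For an extension $W$ listed in Lemma~\ref{poles}, let $a_W\ge0$ be the order of the pole of $G/F^m$ along $W$. Put
$$
T=\sum_Wa_W(\ell_W/12)^{17/2}.
$$
Suppose $a_W>0$. The quasi-pullback of $G/F^m$ to a hyperplane $\cD_v$ of $W$ is a meromorphic form of weight $-a_W$ for $K=L_W$. So its polar divisor has degree at least $a_W$.

Its poles come from the vectors $v'$ belonging to the extensions $W'$ of the list. Write $\ell=\ell_W$, $\ell'=\ell_{W'}$ and $(v,v')=\tau/12$. For $v'$ of a fixed class, $\tau$ lies in one residue class modulo $12$. For fixed $\tau$, the projection to $K^\vee$ is injective, and its image lies in one coset of $K$. The projections have norm $2n$, where
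$$
n=\frac{\ell'}{12}\Bigl(1-\frac{\tau^2}{4\ell\ell'}\Bigr).
$$
Since $\ell,\ell'\le8$, we have
$$
\sum_{\tau^2<4\ell\ell'}\Bigl(1-\frac{\tau^2}{4\ell\ell'}\Bigr)^{17/2}
\le\sum_\tau e^{-17\tau^2/512}\le\sum_{i\in\ZZ}e^{-17(12i)^2/512}<1.017,
$$
where the second inequality follows from Poisson summation. As $320.8\cdot1.005\cdot1.017<328$, we obtain
$$
a_W\le\frac{328}{\sqrt{24\ell_W}}\,T .
$$
This holds trivially if $a_W=0$.

For $\ell=8,6,5,4,3,2,1$ the list contains $1,2,2,8,5,4,2$ extensions respectively. Therefore
$$
\sum_W\frac{(\ell_W/12)^{17/2}}{\sqrt{24\ell_W}}
<(2300+461+108+72+5+1+1)\cdot10^{-6}<0.00295 .
$$
Hence $T\le0.97\,T$, and so $T=0$. Thus $G/F^m$ is holomorphic of weight $0$, and it is constant.
\end{proof}

\section{The divisors of determinant $145$ and $132$}\label{secrest}

It remains to prove Theorem~\ref{fibre}(ii). Let $G\in R_m$ vanish on $Z_{12}$. We use vectors with the following products. The two entries marked with a dot are not needed.
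$$
\begin{array}{c|ccccc}
&h&x_{23}&x_{41}&x_{30}&e\\ \hline
h&96&23&41&30&12\\
x_{23}&23&4&10&7&3\\
x_{41}&41&10&16&13&5\\
x_{30}&30&7&13&8&\cdot\\
e&12&3&5&\cdot&0
\end{array}
$$
Thus $\latt{h,x_r}=\Lambda_r$ and $\latt{h,e}=\Lambda_{12}$.

\begin{lemma}\label{145}
The form $G$ vanishes on $Z_{23}$ and on $Z_{41}$.
\end{lemma}

\begin{proof}
Multiplication by $31$ is an isometry of $D(L)$. It preserves $Z_{12}$ and exchanges $Z_{23}$ with $Z_{41}$. So it is enough to consider $Z_{23}$.

The extensions $W=\Lambda_{23}+\ZZ e$ and $W'=\Lambda_{23}+\ZZ x_{41}$ both have determinant $216$. Their classes are generators of $D(\Lambda_{23})\cong\ZZ/145\ZZ$ with the same square, so they are equivalent. Suppose that $G$ does not vanish on $Z_{23}$. Then the symmetrisation of its restriction is a form $G'$ of some type $(19m',m')$ on $\Lambda_{23}$. It has the same order $j$ along $W$ and $W'$, and $j>0$ because $G$ vanishes on $Z_{12}$.

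The vectors $f=h-4e$ and $z=e+f-x_{23}$ are a standard basis of a hyperbolic plane in $W$. Its complement is spanned by $w=e-12z-9f$, and $w^2=-216$. So $W=M_{108}$. The products of $x_{41}$ with $f,z,w$ are $(21,16,-376)$, which shows that $W+\ZZ x_{41}=[56;320]$. Proposition~\ref{rank3}(f) and \eqref{inherit} now give $19m'+j\ge19m'+2j$, a contradiction.
\end{proof}

\begin{lemma}\label{132}
Every form of type $(k,m')$ on $\Lambda_{30}$ has $k\ge19m'$.
\end{lemma}

\begin{proof}
The extensions $W=\Lambda_{30}+\ZZ x_{23}$ and $W'=\Lambda_{30}+\ZZ x_{41}$ both have determinant $196$. Their classes in $D(\Lambda_{30})\cong(\ZZ/2\ZZ)^2\times\ZZ/33\ZZ$ have the same $2$-part, and their odd parts are generators with the same square. After symmetrisation we may therefore assume that the form has the same order $j$ along both.

Adjoin a root $x$ whose products with $h,x_{23},x_{41},x_{30}$ are $(16,2,7,4)$. Its projection to $W^\vee$ is $(8x_{23}+4x_{30}-2h)/7$, which is isotropic. So $\Lambda=W+\ZZ x$ has norm $2$ and determinant $392$. Its double has norm $2$ and class of order $7$.

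The vector $x_{30}-x_{23}+x$ is isotropic, has divisor $1$ and is orthogonal to the root $x_{30}-x_{23}$. So $\Lambda\cong N_{98}$ is lattice VI, and the double is good by Lemma~\ref{good}. The extension $\Lambda+\ZZ x_{41}$ has determinant $572$, so it is the one in the list \eqref{list}. Lemma~\ref{descent}, applied to the quasi-pullback to $W$, together with \eqref{inherit}, gives $k+j\ge19m'+j$.
\end{proof}

\begin{lemma}
The form $G$ vanishes on $Z_{30}$.
\end{lemma}

\begin{proof}
Suppose not, and let $\cD_v$ be a hyperplane of $Z_{30}$. The restriction $G_0$ of $GF_1$ to $\cD_v$ has type $(19(m+1),m+1)$. The quasi-pullback $\psi_0$ of $F_2/F_1$ is a meromorphic form of weight $1$.

We claim that each zero hyperplane of $\psi_0$ is cut out on $\cD_v$ by a hyperplane on which $GF_1$ vanishes, other than the hyperplane of a root orthogonal to $v$. By Lemmas~\ref{mu} and~\ref{145} this is clear, except for the intersections with other hyperplanes $\cD_{v'}$ of $Z_{30}$.

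Take $v$ and $v'$ of class $30$. Both have norm $132/96$, and $-96(v,v')$ is congruent to $36$ modulo $96$. So if the hyperplanes meet, it is $36$ or $-60$. In the first case $v-v'$ is a root not orthogonal to $v$. In the second case $v+v'$ has class $-36$ and norm $144/96$, and $\mu_1(36)>0$. This proves the claim.

It follows that for large $n$ the quotient $G_0^n/\psi_0$ is a holomorphic form of type $(19(m+1)n-1,(m+1)n)$ on $\Lambda_{30}$. This contradicts Lemma~\ref{132}.
\end{proof}

This completes the proof of Theorem~\ref{fibre}, and hence of Theorem~\ref{main}.

\end{document}
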